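\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm{d}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\cI{\mathcal{I}}
\newcommand\cT{\mathcal{T}}
\newcommand\cO{\mathcal{O}}
\newcommand\one{\mathbf{1}}
\newcommand\err{\operatorname{err}}
\newcommand\Err{\operatorname{Err}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Exponential growth of Sobolev norms for logNLS]{Exponential growth of Sobolev norms for the logarithmic Schr\"odinger equation}
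\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast Sobolev norms above the energy level can grow for the focusing or defocusing logarithmic Schr\"odinger equation on $\R^d$, $d\ge2$. For solutions with finite energy and finite variance, the $H^s$-norms with $s\le1$ are known to grow at most like $(\log t)^{s/2}$. We show that for every $s>1$, a dense set of smooth initial data generates solutions whose $H^s$-norm is exponentially large for all large times, and that a generic solution grows exponentially along a sequence of times. For $1<s\le2$ we prove an exponential upper bound as well, so that this type of growth is optimal. The proof rests on a frequency-doubling cascade whose steps all have the same duration, and which is steered by fast Gaussian waves contained in the initial datum.
\end{abstract}

\maketitle

\section{Introduction}

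We study the large time behavior of the logarithmic Schr\"odinger equation
\begin{equation}\label{logNLS}\tag{logNLS}
i\partial_tu+\Delta u=\lambda u\log|u|^2,\qquad u(0)=\varphi,
\end{equation}
on $\R^d$, for both the \emph{defocusing} sign $\lambda>0$ and the \emph{focusing} sign $\lambda<0$. The mass and the energy,
\[
\int_{\R^d}|u|^2\qquad\text{and}\qquad\int_{\R^d}|\nabla u|^2+\lambda\int_{\R^d}|u|^2\log|u|^2,
\]
are constants of motion.

The model is due to \textsc{Bia\l ynicki-Birula} and \textsc{Mycielski} \cite{BM}. Its Cauchy theory starts with \textsc{Cazenave} and \textsc{Haraux} \cite{CH} and was developed in \cite{CG,HO,CHO}; see also the survey \cite{Carles}. Two features of the equation are essential here. Gaussian data remain Gaussian, and the amplitude of a solution plays no role:
\begin{equation}\label{eq:scaling}
u\text{ solves \eqref{logNLS}}\quad\Longrightarrow\quad\kappa e^{-i\lambda t\log|\kappa|^2}u\text{ solves it too, for every }\kappa\in\C\setminus\{0\}.
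\end{equation}

Up to the energy level, the behavior of Sobolev norms is understood. In the focusing case the $H^1$-norm of a finite energy solution is bounded \cite{CH}. In the defocusing case, \textsc{Carles} and \textsc{Gallagher} \cite[Corollary 1.10]{CG} proved that every nonzero $H^1$ solution with finite variance satisfies
\begin{equation}\label{eq:CG}
(\log t)^{s/2}\lesssim\|u(t)\|_{\dot H^s}\lesssim(\log t)^{s/2}\qquad\text{as }t\to\infty,\quad0<s\le1.
\end{equation}
Much less is known for $s>1$. Differentiating the equation in time propagates $H^2$ regularity \cite{CG,HO}, with a bound which is exponential in $t$. \textsc{Chauleur} and \textsc{Ferriere} \cite{CF} went further for short times in dimension one. They showed that a simple zero of an odd solution destroys $H^s$ regularity for $s>\frac72$, and that $H^3$ regularity persists locally in time for a class of odd solutions on an interval. They present the propagation of high regularity together with its quantitative counterpart, the growth of Sobolev norms, for which they recall \eqref{eq:CG}. The large time size of the norms above $H^1$ has, to our knowledge, remained unknown.

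There are two natural guesses. Gaussian solutions obey \eqref{eq:CG} for all $s>0$ when $\lambda>0$, and they are bounded in every $H^s$ when $\lambda<0$; one may expect all solutions to behave in this way. More cautiously, one may expect polynomial bounds, like those of \textsc{Bourgain} \cite{Bourgain96} and \textsc{Staffilani} \cite{Staffilani} for smooth nonlinearities. We prove that both guesses are false in dimension $d\ge2$. \emph{For every $s>1$ the $H^s$-norm can grow exponentially, and generically it does so along a sequence of times.} The exponential bound obtained from Gronwall's lemma therefore describes an actual behavior of the equation.

The existence of unbounded Sobolev orbits for Hamiltonian Schr\"odinger equations is a question of \textsc{Bourgain} \cite{Bourgain00}. For the cubic equation on $\T^2$, arbitrarily large finite growth was obtained in \cite{CKSTT,GK}. Unbounded orbits were constructed for modified nonlinearities by \textsc{Hani} \cite{Hani}, and on $\R\times\T^d$, with a growth slower than any power of $\log t$, by \textsc{Hani}, \textsc{Pausader}, \textsc{Tzvetkov} and \textsc{Visciglia} \cite{HPTV}. Faster growth is known for some integrable nonlocal models. It is polynomial for the Calogero--Moser derivative equation \cite{GL}, generically superpolynomial for the cubic Szeg\H o equation \cite{GG}, and exponential for a perturbation of the latter \cite{Xu}. We know of no earlier example of exponential growth for an autonomous Schr\"odinger equation on $\R^d$ with a local, gauge invariant nonlinearity.

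As in \cite{CKSTT}, our growth comes from a resonant system which moves energy through successive generations of modes. One-dimensional resonances of higher order were used in \cite{GT}. We reach the resonant system by weakly nonlinear geometric optics in the spirit of \cite{CDS}, and the Baire argument is of the kind used in \cite{Hani,GG}. The new point is that, by \eqref{eq:scaling}, all generations can be made to last the \emph{same} time, provided the larger waves left over from earlier generations are moved out of the way. We move them by means of very large and very fast Gaussian waves, which act as short pulses of a strong potential. Strong short pulses of \emph{external} potentials are the basis of the controllability results of \textsc{Beauchard}, \textsc{Carles} and \textsc{Pozzoli} \cite{BCP}. Here there is no external control, and the pulses are part of the initial datum.

Section \ref{sec:results} contains the functional setting and the statements, and Section \ref{sec:upper} the upper bound. In Section \ref{sec:toy} we build the cascade in a resonant toy model, in which modes may be erased and inserted by hand. Section \ref{sec:profile} realizes these operations within an autonomous profile equation. We return to \eqref{logNLS} in Section \ref{sec:superposition}, and list some open problems in Section \ref{sec:conclusion}.

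\section{Functional setting and main results}\label{sec:results}

\subsection{Notations}
We write $F(\zeta)=\zeta\log|\zeta|^2$, with $F(0)=0$, and $\log_+=\max(\log,0)$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and the scalar product of $L^2$, on a domain which is clear from the context. For $s\ge1$ we set
\[
\Sigma^s=\{f\in H^s(\R^d)\mid|x|f\in L^2(\R^d)\},\qquad\|f\|_{\Sigma^s}=\|f\|_{H^s}+\||x|f\|,
\]
and we put $\|f\|_{H^s}=+\infty$ when $f\notin H^s$. When $d\ge2$, points of $\R^d$ are written $x=(x',z)\in\R^{d-1}\times\R$, and $x_1$ is the first coordinate of $x'$.

The torus $\T=\R/2\pi\Z$ carries its normalized measure, and $v_n$ is the $n$-th Fourier coefficient of $v$. For $S\subset\Z$, $P_S$ is the projection on the modes $n\in S$, and $P_{\le K}$ is the projection on the modes $|n|\le K$. Constants may depend on all parameters which have already been fixed.

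\subsection{Background on the logarithmic Schr\"odinger equation}
We use the following result of \cite[Theorem 1.5]{CG} and \cite[Theorem 1.1]{HO}.

\begin{lemma}\label{lem:cauchy}
Let $\lambda\ne0$ and $\varphi\in\Sigma^1$. Then \eqref{logNLS} has a unique solution $u\in C(\R;H^1)\cap L^\infty_{\rm loc}(\R;\Sigma^1)$, and $\|u(t)\|=\|\varphi\|$ for all $t$.
\end{lemma}

The space $\Sigma^1$ embeds in $L^r$ for $r$ close to $2$, and $|F(\zeta)|\le C_\delta(|\zeta|^{1-\delta}+|\zeta|^{1+\delta})$ for $0<\delta<1$. Hence
\begin{equation}\label{eq:FL2}
\|F(f)\|\le C(1+\|f\|_{\Sigma^1}^2),
\end{equation}
and the solution satisfies $F(u)\in C(\R;L^2)$ and $u\in C^1(\R;H^{-1})$.

\begin{lemma}\label{lem:pointwise}
For all $a,b\in\C$,
\begin{gather}
\big|\Im\big((F(a)-F(b))(\bar a-\bar b)\big)\big|\le2|a-b|^2,\label{eq:F1}\\
\big|F(a+b)-F(a)-b\log_+|a|^2\big|\le C|b|\big(1+\big|\log|b|\big|\big),\label{eq:F2}\\
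|F(a+b)-F(a)-F(b)|\le C\sqrt{|a||b|}.\label{eq:F3}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:F1} is \cite[Lemme 1.1.1]{CH}. If $|a|\le2|b|$, each of the three terms in \eqref{eq:F2} is bounded by the right-hand side. If $|a|>2|b|$, then
\[
F(a+b)-F(a)=b\log|a|^2+(a+b)\log|1+b/a|^2=b\log|a|^2+O(|b|),
\]
and $|\log|a|^2-\log_+|a|^2|\le2|\log|b||$. This proves \eqref{eq:F2}. Both sides of \eqref{eq:F3} are symmetric, and are multiplied by $|\kappa|$ when $(a,b)$ is multiplied by $\kappa\in\C$. We may thus assume $a=1$ and $|b|\le1$, in which case the bound is clear. Estimates of this last type underlie the nonlinear superposition results of \cite{Ferriere}.
\end{proof}

An \emph{approximate solution} on $[0,T]$ is a function $v$, bounded in $\Sigma^1$, which is of class $C(H^1)\cap C^1(H^{-1})$ up to the endpoints on each interval of a finite subdivision. It may jump at the points of the subdivision. Its error is
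\[
\Err(v)=\int_0^T\|i\partial_tv+\Delta v-\lambda F(v)\|\dd t+\sum_t\|v(t^+)-v(t^-)\|.
\]

\begin{lemma}\label{lem:stability}
If $u$ is as in Lemma \ref{lem:cauchy} and $v$ is an approximate solution on $[0,T]$, then
\[
\sup_{[0,T]}\|u-v\|\le e^{2|\lambda|T}\big(\|\varphi-v(0)\|+\Err(v)\big).
\]
\end{lemma}

\begin{proof}
Let $r=i\partial_tv+\Delta v-\lambda F(v)$. Between two jumps, \eqref{eq:F1} gives
\[
\tfrac{\mathrm d}{\mathrm dt}\|u-v\|^2\le4|\lambda|\|u-v\|^2+2\|r\|\|u-v\|.
\]
We conclude by Gronwall's lemma and the triangle inequality.
\end{proof}

Finally, let $g_0$ be the solution of the one-dimensional equation with datum $e^{-z^2/2}$. It is a Gaussian for all times, with coefficients which are smooth in $t$; see \cite{BM} and \cite[Section 3]{CG}. Since $g_0(-t)=\overline{g_0(t)}$, we have
\begin{equation}\label{eq:gaussian}
\log|g_0(t,z)|^2=\ell(t)-q(t)z^2,\qquad\ell,q\text{ smooth and even},\quad q>0,\quad q(0)=1.
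\end{equation}

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $d\ge2$, $\lambda\ne0$ and $s>1$. There is $\gamma>0$, depending only on $s$, with the following properties.
\begin{enumerate}
\item[(i)] There is a dense subset of $\Sigma^s$, made of $C^\infty$ functions, such that for every $\varphi$ in this set the solution of \eqref{logNLS} satisfies
\[
\|u(t)\|_{H^s}\ge e^{\gamma|\lambda|t}\qquad\text{for all sufficiently large }t.
\]
\item[(ii)] For every $\varphi$ in a dense $G_\delta$ subset of $\Sigma^s$,
\[
\limsup_{t\to+\infty}e^{-\gamma|\lambda|t}\|u(t)\|_{H^s}=+\infty.
\]
\end{enumerate}
\end{theorem}

For $s\le2$ these norms are finite, and they cannot grow faster than exponentially.

\begin{proposition}\label{prop:upper}
Let $d\ge1$, $\lambda\ne0$ and $1\le s\le2$. There is $C=C(d,\lambda,s)$ such that $\|u(t)\|_{\Sigma^s}\le Ce^{Ct}\|\varphi\|_{\Sigma^s}$ for all $\varphi\in\Sigma^s$ and $t\ge0$.
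\end{proposition}

Thus, for $1<s\le2$, the solutions of Theorem \ref{th:main}(i) satisfy
\[
\gamma|\lambda|t\le\log\|u(t)\|_{H^s}\le Ct\qquad\text{for large }t.
\]
The same solutions are bounded in $H^1$ if $\lambda<0$, and obey \eqref{eq:CG} if $\lambda>0$. The restriction $s\le1$ in \eqref{eq:CG} is therefore optimal when $d\ge2$.

\begin{remark}
In the focusing case, the Gaussian standing wave is orbitally stable in the energy space \cite{Cazenave,Ardila}. By Theorem \ref{th:main}, each of its neighborhoods in $\Sigma^s$, $s>1$, contains data with exponentially growing $H^s$-norm.
\end{remark}

\begin{remark}
For $s>2$ we do not claim that $\|u(t)\|_{H^s}$ is finite; compare \cite{CF}. The mechanism behind Theorem \ref{th:main} is however different from the loss of regularity found there: the transfer of energy takes place in regions where the solution stays away from zero at leading order.
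\end{remark}

The proof of Theorem \ref{th:main} has three steps.
\begin{itemize}
\item On a constant background of comparable size, a standing wave $\cos(Nx_1)$ gives almost all its energy to $\cos(2Nx_1)$ in a time $T_0$ which depends neither on $N$ nor on the amplitude. This multiplies its $H^s$-norm by almost $2^{s-1}$. To iterate, one has to renew the background and erase the unwanted modes (Section \ref{sec:toy}).
\item We store the backgrounds in disjoint layers in the variable $z$, and we use Gaussian waves to move selected modes from one layer to the next (Section \ref{sec:profile}). All these auxiliary waves have frequencies which are bounded as $N\to\infty$. However large they are, their cost in $H^s$ is negligible.
\item By \eqref{eq:scaling}, a cascade with $J$ generations can be made small in $\Sigma^s$ and added, far away, to any solution. We do this for all large $J$ (Section \ref{sec:superposition}).
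\end{itemize}

\section{The upper bound}\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By \eqref{eq:scaling} we may assume $\|\varphi\|_{\Sigma^s}=1$. Comparing $u$ with its space translates in Lemma \ref{lem:stability} gives $\|\nabla u(t)\|\le e^{2|\lambda|t}\|\nabla\varphi\|$. The continuity equation for $|u|^2$, tested against truncations of $|x|^2$, gives $\||x|u(t)\|\le\||x|\varphi\|+2\int_0^t\|\nabla u\|$. This settles $s=1$.

Let $s=2$. We compare $u$ with its time translates, and then with the constant function $\varphi$:
\[
\|u(t+\delta)-u(t)\|\le e^{2|\lambda|t}\|u(\delta)-\varphi\|\le e^{2|\lambda|(t+\delta)}\,\delta\,\|\Delta\varphi-\lambda F(\varphi)\|.
\]
Hence $\|\partial_tu(t)\|\le Ce^{2|\lambda|t}$. The equation, \eqref{eq:FL2} and the case $s=1$ then bound $\|\Delta u(t)\|$.

For $1<s<2$ we use nonlinear interpolation \cite{Tartar}. For dyadic $\mu\ge1$, let $\varphi_\mu$ be a smooth truncation of $\varphi$ to frequencies $|\xi|\lesssim\mu$, so that $\||x|\varphi_\mu\|\le C$. We compare $u$ with the solution issued from $\varphi_\mu$, to which the case $s=2$ applies:
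\[
\|\one_{|\xi|\ge\mu}\widehat u(t)\|\le Ce^{Ct}\big(\|\varphi-\varphi_\mu\|+\mu^{-2}\|\varphi_\mu\|_{H^2}+\mu^{-2}\big).
\]
After multiplication by $\mu^s$, the sequence in parentheses is bounded in $\ell^2$, because $\|\varphi\|_{H^s}\le1$ and $0<s<2$.
\end{proof}

From now on, $d\ge2$, $\lambda\ne0$ and $s>1$ are fixed.

\section{Resonant toy model}\label{sec:toy}

\subsection{The resonant flow}
To $v\in H^1(\T)$ we associate its free evolution and the resonant part of the nonlinearity:
\[
v^\sharp(\sigma,\theta)=\sum_{n\in\Z}v_ne^{i(n\theta-n^2\sigma)},\qquad\cR(v)_n=\int_{\T^2}F(v^\sharp)\,e^{-i(n\theta-n^2\sigma)}.
\]
In other words, $\cR(v)^\sharp$ is the orthogonal projection of $F(v^\sharp)$ on the free waves in $L^2(\T^2)$. In particular $\langle\cR(v),w\rangle=\langle F(v^\sharp),w^\sharp\rangle$, and the pointwise bounds of Lemma \ref{lem:pointwise} yield $L^2(\T)$ bounds for $\cR$. Since $\|v^\sharp\|_{L^\infty}\lesssim\|v\|^{1/2}\|v\|_{H^1}^{1/2}$, the map $\cR$ is uniformly continuous for the $L^2$ distance on bounded subsets of $H^1(\T)$. It preserves even functions, it coincides with $F$ on constants, and
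\begin{equation}\label{eq:Rsym}
\cR(\kappa v)=\kappa\cR(v)+\kappa v\log|\kappa|^2,\qquad\cR\big(v(k\,\cdot)\big)=\cR(v)(k\,\cdot)
\end{equation}
for $\kappa\in\C$ and integers $k\ge1$. The last identity holds because $v(k\,\cdot)^\sharp(\sigma,\theta)=v^\sharp(k^2\sigma,k\theta)$.

\begin{lemma}\label{lem:flow}
For $v\in H^1(\T)$, the equation $i\dot w=\lambda\cR(w)$ with $w(0)=v$ has a unique solution $w(t)=\cS_tv$ in $C^1(\R;L^2)\cap L^\infty(\R;H^1)$. Moreover
\[
\|\cS_tv\|_{H^1}\le\|v\|_{H^1},\qquad\|\cS_tv-\cS_t\tilde v\|\le e^{2|\lambda||t|}\|v-\tilde v\|.
\]
\end{lemma}

\begin{proof}
For a trigonometric polynomial $v$ we have $\Im\langle\cR(v),v\rangle=0$. Setting $\rho=|v^\sharp|^2$ and using $(\partial_\theta^2v)^\sharp=-i\partial_\sigma v^\sharp$, we also have
\[
\Im\langle\cR(v),\partial_\theta^2v\rangle=\frac12\int_{\T^2}\partial_\sigma(\rho\log\rho-\rho)=0.
\]
The Galerkin system $i\dot w=\lambda P_{\le K}\cR(w)$, $w(0)=P_{\le K}v$, has a solution by Peano's theorem, and this solution conserves the $H^1$-norm. Its time derivative is bounded in $L^2$ uniformly in $K$, so Ascoli's theorem provides a solution in the limit $K\to\infty$. Uniqueness and the Lipschitz bound follow from \eqref{eq:F1}.
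\end{proof}

\subsection{Frequency doubling}
Let $e_1=2\cos\theta$, $e_2=2\cos2\theta$ and $P=P_{\{\pm1,\pm2\}}$. On a large enough constant background, the interaction of these modes can be computed exactly.

\begin{lemma}\label{lem:explicit}
Let $W=be_1+ce_2$ and $A\in\C$, with $|A|>2|b|+2|c|$. Then
\[
P\cR(A+W)=(1+\log|A|^2)W+\frac{4c\bar b^3}{3\bar A^3}\,e_1+\frac{b^4}{3A^3}\,e_2.
\]
\end{lemma}

\begin{proof}
Let $\omega=W^\sharp=be^{-i\sigma}e_1+ce^{-4i\sigma}e_2$. As $\sup|\omega|<|A|$, the expansion
\[
F(A+\omega)=F(A)+(1+\log|A|^2)\omega+\sum_{k\ge2}\frac{(-1)^k}{k(k-1)}\frac{\omega^k}{A^{k-1}}+(A+\omega)\sum_{k\ge1}\frac{(-1)^{k+1}}{k}\frac{\bar\omega^k}{\bar A^k}
\]
converges uniformly. We look for multiples of $e^{-i\sigma}$ and of $e^{-4i\sigma}$ in the two series. The first series contains no multiple of $e^{-i\sigma}$, and its only multiple of $e^{-4i\sigma}$ is $\frac1{12}A^{-3}b^4e^{-4i\sigma}e_1^4$. The last term contains no multiple of $e^{-4i\sigma}$, and its only multiple of $e^{-i\sigma}$ is $\frac13\bar A^{-3}c\bar b^3e^{-i\sigma}e_2e_1^3$. Finally, the coefficient of $e^{\pm2i\theta}$ in $e_1^4$ and the coefficient of $e^{\pm i\theta}$ in $e_2e_1^3$ are both equal to $4$.
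\end{proof}

Let $y$ be the solution of
\[
\dot y=\tfrac{2|\lambda|}{81}(1-y^2)^2,\qquad y(0)=0,
\]
which increases to $1$. Let $\mu=\lambda(1+\log9)$, choose $\nu\in\C$ with $\nu^3=-i\lambda/|\lambda|$, and set
\[
A(t)=3\nu e^{-i\mu t},\qquad W(t)=e^{-i\mu t}\Big(\sqrt{1-y^2}\,e_1+\frac y2\,e_2\Big).
\]
Since $2\sqrt{1-y^2}+y\le\sqrt5<3$, Lemma \ref{lem:explicit} applies, and a direct computation gives
\begin{equation}\label{eq:ODE}
i\dot W=\lambda P\cR(A+W),\qquad W(0)=e_1.
\end{equation}
Because $s>1$, we can fix $\varrho$ and $T_0>0$ such that
\begin{equation}\label{eq:rho}
2^{-s}<\varrho<\tfrac12y(T_0),
\end{equation}
with $\varrho$ and $|\lambda|T_0$ depending only on $s$.

\begin{lemma}\label{lem:cycle}
Let $p\ge1$ and $\delta=T_0/p$. Define $W^0=e_1$ and $W^{k+1}=P\cS_\delta(A(k\delta)+W^k)$. If $p$ is large enough, then $W^p=b_*e_1+c_*e_2$ with $|c_*|\ge\varrho$.
\end{lemma}

\begin{proof}
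All the $W^k$ are even. By Lemma \ref{lem:flow} and the uniform continuity of $\cR$, we have $\cS_\delta v=v-i\lambda\delta\cR(v)+o(\delta)$ in $L^2$, uniformly on bounded subsets of $H^1$. Together with \eqref{eq:ODE} and the Lipschitz bound, this gives, uniformly in $k<p$,
\[
\|W^{k+1}-W((k+1)\delta)\|\le e^{2|\lambda|\delta}\|W^k-W(k\delta)\|+o(\delta).
\]
Hence $W^p\to W(T_0)$ as $p\to\infty$, and we conclude by \eqref{eq:rho}.
\end{proof}

We fix such a $p$, and we set $t_m=m\delta$.

\subsection{The cascade}
Let $J\ge1$, and put
\[
T=(J+2)T_0,\qquad I_J=[(J+1)T_0,(J+2)T_0].
\]
For $0\le m\le Jp$, write $m=jp+k$ with $0\le k<p$. Define $S_m=\{\pm2^j\}$ if $k=0$, and $S_m=\{\pm2^j,\pm2^{j+1}\}$ otherwise.

\begin{proposition}\label{prop:cascade}
There are constants $A_0,\dots,A_{Jp}\in\C$ with the following property. Let $v$ evolve by the flow $\cS$ on $[0,T]$ outside the times $t_1,\dots,t_{Jp}$, with
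\begin{equation}\label{eq:reset}
v(0)=A_0+e_1,\qquad v(t_m^+)=A_m+P_{S_m}v(t_m^-)\quad(1\le m\le Jp).
\end{equation}
Then $|v_{2^J}(t)|\ge\varrho^J$ for $t\in I_J$.
\end{proposition}

\begin{proof}
For $0\le k<p$ we take $A_k=A(k\delta)$. By Lemma \ref{lem:cycle}, $P_{S_p}v(T_0^-)=c_*e_2$.

Suppose that $1\le j<J$ and $P_{S_{jp}}v(t_{jp}^-)=\alpha_je_1(2^j\theta)$, with $|\alpha_j|=|c_*|^j$. Set
\[
\kappa(t)=\alpha_je^{-i\lambda(t-jT_0)\log|\alpha_j|^2},\qquad A_{jp+k}=\kappa(t_{jp+k})A_k\quad(0\le k<p).
\]
By \eqref{eq:Rsym}, $v(t,\theta)=\kappa(t)v(t-jT_0,2^j\theta)$ for $jT_0<t<(j+1)T_0$. The same property thus holds at rank $j+1$.

Finally we take $A_{Jp}=0$. Since $F(e_1^\sharp)=e^{-i\sigma}F(e_1)$, and $F(e_1)$ is real and even, $\cR(e_1)$ is a real multiple of $e_1$. By \eqref{eq:Rsym}, after the time $JT_0$ the function $\alpha_Je_1(2^J\theta)$ only changes by a phase.
\end{proof}

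\section{The profile equation}\label{sec:profile}

We now remove the artificial resets \eqref{eq:reset}. A \emph{profile} is a finite sum $f=\sum_nf_n(X,z)e^{in\theta}$, with $(X,z)\in\R^{d-1}\times\R$ and $f_n\in C_c^\infty(\R^d)$. Its norm is that of $L^2(\R^d\times\T)$. The operations $\cR$ and $\sharp$ act in the variable $\theta$. The profile equation is
\begin{equation}\label{eq:profile}
i\partial_tw+\cL w=\lambda\cR(w),\qquad(\cL w)_n=(2in\partial_{X_1}+\partial_z^2)w_n.
\end{equation}
We will only need approximate solutions of it. A \emph{path} is a function $w$ on $[0,T]$, with values in the profiles, such that:
\begin{itemize}
\item its modes lie in a fixed finite set, and its coefficients are supported in a fixed compact set;
\item on each interval of a finite subdivision, the coefficients are of class $C^1$ in time, up to the endpoints, with values in $C^\infty(\R^d)$.
\end{itemize}
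The error of a path is
\[
\err(w)=\int_0^T\|i\partial_tw+\cL w-\lambda\cR(w)\|\dd t+\sum_t\|w(t^+)-w(t^-)\|.
\]
This section is devoted to the following result.

\begin{proposition}\label{prop:profile}
Let $J\ge1$ and $\eps>0$. There exist a nonzero $a\in C_c^\infty(\R^d)$, a translate $\tilde a$ of $a$, and a path $w$ on $[0,T]$, such that $\err(w)\le\eps\|a\|$ and
\begin{equation}\label{eq:endpoints}
w(0)=w_0(0)+a\,e_1,\qquad|\langle w_{2^J}(t),\tilde a\rangle|\ge\varrho^J\|a\|^2\quad\text{for }t\in I_J.
\end{equation}
\end{proposition}

No bound is claimed on the zero mode $w_0(0)$, which will be extremely large.

We first allow two special kinds of jumps, which depend on a length $h>0$. For a finite set $S\subset\Z$, and for a finite union $\Omega$ of bounded boxes of $\R^{d-1}$, let
\begin{gather*}
(\cT_Sf)_n(X,z)=f_n\big(X,z-(|S|-\one_S(n))h\big),\\
\Phi_\Omega f=\one_\Omega(X)f(X,z-h,\theta)+\one_{\Omega^c}(X)f(X,z,\theta).
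\end{gather*}
A jump at a time $t\in(0,T)$ is a \emph{sorting} if $w(t^+)=\cT_Sw(t^-)$ for some $S$. It is a \emph{push} if $w(t^+)=\Phi_\Omega w(t^-)$ for some $\Omega$, and $w(t^-)$ vanishes for $X$ near $\partial\Omega$. We denote by $\err_{\rm sort}(w)$, respectively $\err_{\rm push}(w)$, the error in which the sortings, respectively the pushes, are not counted.

\subsection{From resets to sortings}

\begin{lemma}\label{lem:layers}
Let $J\ge1$ and $\eps>0$. There exist $h$, $a$, $\tilde a$ and a path $w$ satisfying \eqref{eq:endpoints}, with $\err_{\rm sort}(w)\le\eps\|a\|$, whose only jumps are sortings at the times $t_1,\dots,t_{Jp}$.
\end{lemma}

\begin{proof}
We define functions $v^0,\dots,v^{Jp}$ of $(t,\theta)$, one for each layer. Initially $v^0=A_0+e_1$. For $k\ge1$, $v^k(0)$ is the constant which the flow $\cS$ takes to $A_k$ at time $t_k$. Each $v^k$ evolves by $\cS$, except at the times $t_m$, $1\le m\le Jp$, when the modes in $S_m$ move up by one layer:
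\[
v^k(t_m^+)=(1-P_{S_m})v^k(t_m^-)+P_{S_m}v^{k-1}(t_m^-),\qquad v^{-1}=0.
\]
Since $0\notin S_m$, we see by induction that $v^k$ is constant in $\theta$ before the time $t_k$. In particular nothing ever leaves the last layer, and $v^m(t_m^+)=A_m+P_{S_m}v^{m-1}(t_m^-)$. Hence $v^m$ coincides with the function $v$ of Proposition \ref{prop:cascade} on $(t_m,t_{m+1})$, and $v^{Jp}=v$ on $I_J$. All the $v^k$ are bounded in $H^1(\T)$.

Let $\chi\in C_c^\infty((0,1)^d)$ be nonzero, with $0\le\chi\le1$, and let $a=\chi(\cdot/h)$. With $K\ge2^J$ and $n(t)=\sum_{0<t_m\le t}|S_m|$, where $m\le Jp$, we set
\[
w(t,X,z,\theta)=\sum_{k=0}^{Jp}a\big(X,z+(k-n(t))h\big)\,P_{\le K}v^k(t,\theta).
\]
The terms of this sum have disjoint supports, and $w(t_m^+)=\cT_{S_m}w(t_m^-)$. Property \eqref{eq:endpoints} holds, with $\tilde a$ the envelope of the last layer during $I_J$.

By \eqref{eq:Rsym}, the residual in the $k$-th layer is a translate of
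\[
\lambda a\big(P_{\le K}\cR(v^k)-\cR(P_{\le K}v^k)\big)-\lambda(a\log a^2)P_{\le K}v^k+\cL(aP_{\le K}v^k).
\]
We make each term small with respect to $\|a\|$, uniformly in time. For the first one we take $K$ large, using the continuity of $\cR$ and the compactness of $H^1(\T)\subset L^2(\T)$. For the second one we take $\chi$ close to the indicator function of the cube, so that $\|\chi\log\chi^2\|/\|\chi\|$ is small. For the third one we then take $h$ large.
\end{proof}

The length $h$ is now fixed.

\subsection{From sortings to pushes}
A push acts in the same way on all modes. The modes can nevertheless be told apart, because they travel at different speeds in the direction $X_1$.

\begin{lemma}\label{lem:sorting}
Let $w$ be a path and $\eps>0$. There is a path $\tilde w$ such that $\err_{\rm push}(\tilde w)\le\err_{\rm sort}(w)+\eps$. It coincides with $w$, and has no push, outside an arbitrarily small neighborhood of the jump times of $w$.
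\end{lemma}

\begin{proof}
We treat each sorting separately. Translating time, assume that it occurs at $t=0$, and write $f=w(0^-)$ and $S=\{n_1,\dots,n_r\}$. Let $K$ bound the absolute values of the elements of $S$ and of the modes of $f$, and let $M>2K$ be a prime number. Choose a smooth $M$-periodic function $\beta_0:\R\to[0,1]$ which vanishes on $[0,1]$ and near $\Z$, and such that $(1-\beta_0)^2$ has mean at most $2/M$. For small $\eta>0$ let $\beta=\beta_0(X_1/2\eta)$. We call the slab $\{2\eta l\le X_1<2\eta(l+1)\}$ the $l$-th \emph{cell}.

On the window $(0,(rM+1)\eta)$, we let $\tilde w$ start from $\beta f$ and evolve by the transport equations
\[
(\partial_t+2n\partial_{X_1})\tilde w_n=0,
\]
with a push $\Phi_{\Omega_m}$ at each time $m\eta$, $1\le m\le rM$. For $(j-1)M<m\le jM$, the set $\Omega_m$ is the union of the cells of index $l\equiv mn_j\pmod M$, intersected with a fixed box which is large enough to contain all the supports in its interior. Outside the window, $\tilde w=w$.

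In a time $\eta$, the mode $n$ advances by exactly $n$ cells. So $\tilde w$ vanishes near the boundaries of the cells at each time $m\eta$, and these jumps are indeed pushes. Consider the part of the mode $n$ which starts in the cell $l$; we have $l\not\equiv0\pmod M$ by the choice of $\beta_0$. At a step $m$ of the $j$-th block, this part is pushed if and only if
\[
l\equiv m(n_j-n)\pmod M.
\]
This happens exactly once in the block if $n\ne n_j$, and never if $n=n_j$. The mode $n$ is therefore pushed $|S|-\one_S(n)$ times in all. At the end of the window, $\tilde w$ equals $\beta\cT_Sf$, with each mode translated by $O(\eta)$ in $X_1$.

Now fix $M$ and let $\eta\to0$. We have $\limsup\|(1-\beta)f\|^2\le\frac2M\|f\|^2$. Hence the jumps at the two ends of the window add up to at most $2\sqrt{2/M}\|f\|+o(1)$. Inside the window the residual is $\partial_z^2\tilde w-\lambda\cR(\tilde w)$. It is bounded in $L^2$ uniformly in $\eta$, because the supports of the coefficients, their sup norms and those of their $z$-derivatives are bounded. Its time integral thus tends to $0$. We conclude by choosing $M$ large, then $\eta$ small.
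\end{proof}

\subsection{Pushing with Gaussian waves}
The next lemma is the heart of the construction. A push is produced by the passage of a large Gaussian wave carried by the zero mode.

\begin{lemma}\label{lem:push}
Let $w$ be a path and $\eps>0$. There is a path $\tilde w$ such that $\err(\tilde w)\le\err_{\rm push}(w)+\eps$. For $n\ne0$, $\tilde w_n=w_n$ outside an arbitrarily small neighborhood of the times of the pushes.
\end{lemma}

\begin{proof}
Let the pushes $\Phi_{\Omega_j}$ occur at the distinct times $s_j\in(0,T)$, and fix $Z$ such that $w$ is supported in $\{|z|\le Z-2h\}$. All limits in Steps 1 to 3 are taken as a parameter $\tau$ tends to $0^+$.

\smallskip
\emph{Step 1: the Gaussians.} With the notation of \eqref{eq:gaussian}, set
\[
V=\frac{3h}{8\lambda\tau^3},\qquad L=q(\tau)V^2\tau^2,\qquad g(t,z)=e^{L/2-i\lambda Lt}\,e^{i(Vz/2-V^2t/4)}g_0(t,z-Vt).
\]
By \eqref{eq:scaling} and Galilean invariance, $g$ solves the one-dimensional equation, and
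\[
\Lambda(t,z):=\log|g(t,z)|^2=L+\ell(t)-q(t)(z-Vt)^2.
\]
For small $\tau$ we have $q(t)t^2\ge3\tau^2$ whenever $2\tau\le|t|\le T$. Since $|V|\tau\to\infty$, it follows that
\begin{equation}\label{eq:tiny}
\Lambda(t,z)\le-V^2\tau^2\qquad\text{for }|z|\le Z,\quad2\tau\le|t|\le T.
\end{equation}

Let $B_j=\one_{\Omega_j}(X)g(t-s_j,z)$ and $B=\sum_jB_j$. On the zero mode, $\cL$ contains no derivative in $X$, so each $B_j$ is an exact solution of \eqref{eq:profile}. For $j\ne k$, the centers of $B_j$ and $B_k$ stay at distance $|V||s_j-s_k|$, while $L=o(V^2)$. Hence $\int|B_j||B_k|\dd X\dd z\le Ce^{L-cV^2}\to0$ for some $c>0$, uniformly on $[0,T]$. By \eqref{eq:F3},
\begin{equation}\label{eq:B}
\sup_{[0,T]}\|i\partial_tB+\cL B-\lambda F(B)\|\to0.
\end{equation}
We consider $B+v$, where $v=w$ outside the windows $|t-s_j|<2\tau$. In the windows, $v$ will be defined in Step 3.

\smallskip
\emph{Step 2: outside the windows.} By \eqref{eq:tiny}, $B\to0$ uniformly on the support of $w$. By \eqref{eq:F3}, $\cR(B+w)-F(B)-\cR(w)\to0$ in $L^2$, uniformly in time. In view of \eqref{eq:B}, this set of times contributes at most $\err_{\rm push}(w)+o(1)$ to the error of $B+v$.

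\smallskip
\emph{Step 3: inside a window.} Translate time so that $s_j=0$, and write $\Omega=\Omega_j$ and $f=w(0^-)$. Define
\[
U_0(t)=\lambda\one_{|t|\le\tau}\big(L-q(t)V^2t^2\big),\qquad U_1(t)=2\lambda\one_{|t|\le\tau}\,q(t)Vt.
\]
We claim that the potential created by the Gaussian is essentially affine:
\begin{equation}\label{eq:affine}
\int_{-2\tau}^{2\tau}\sup_{|z|\le Z}\big|\lambda\log_+|g(t,z)|^2-U_0(t)-zU_1(t)\big|\dd t=O(\tau).
\end{equation}
Indeed, for $|z|\le Z$ and $|t|\le2\tau$, we have $\Lambda=\Lambda_0+\Lambda_1+O(1)$, where
\[
\Lambda_0=V^2\big(q(\tau)\tau^2-q(t)t^2\big),\qquad\Lambda_1=2q(t)Vtz.
\]
The term $\Lambda_0$ has the sign of $\tau-|t|$, and $|\Lambda_0|\ge\frac12V^2\tau\,|\tau-|t||$, whereas $|\Lambda_1|\le C|V|\tau$. If $|\Lambda_0|>|\Lambda_1|$, the positive part of $\Lambda_0+\Lambda_1$ is $\one_{|t|\le\tau}(\Lambda_0+\Lambda_1)$, and the quantity inside the supremum is $O(1)$. Otherwise $|\tau-|t||\le C/|V|$, and that quantity is $O(|V|\tau)$. This proves \eqref{eq:affine}.

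An affine potential can be integrated explicitly, by the Avron--Herbst formula \cite{AH}. Let $\xi,r,\alpha$ vanish at $t=-2\tau$ and solve
\[
\dot\xi=-U_1,\qquad\dot r=2\xi,\qquad\dot\alpha=\xi^2+U_0.
\]
In the window we set
\[
v=\one_{\Omega^c}f+\one_\Omega\,e^{i(\xi(t)z-\alpha(t))}f(X,z-r(t),\theta).
\]
This is a profile, since $f$ vanishes near $\partial\Omega$. As $U_1$ is odd, $\xi(t)=0$ for $|t|\ge\tau$. For $|t|\le\tau$,
\[
\xi(t)=2\lambda V\int_{|t|}^\tau q(t')t'\dd t'=\lambda V(\tau^2-t^2)(1+o(1)).
\]
So $r$ is nondecreasing, and $r(2\tau)=\frac83\lambda V\tau^3(1+o(1))\to h$. In particular $v$ is supported in $\{|z|\le Z\}$, and $v^\sharp$ is bounded uniformly in $\tau$.

Next, $\alpha(2\tau)=\frac43\lambda V^2\tau^3(1+o(1))$. This is a continuous function of $\tau$ whose modulus tends to infinity. We may therefore let $\tau\to0$ along a sequence for which $\alpha(2\tau)\in2\pi\Z$; the same sequence works for all windows. Then
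\[
v(-2\tau)=f=w(0^-),\qquad v(2\tau)\to\Phi_\Omega f=w(0^+),
\]
so the jumps at both ends of the window tend to $0$.

It remains to estimate the residual. Below, $O(1)$ denotes a term which is bounded in $L^2$ uniformly in $t$ and $\tau$. Differentiating $v$, we find
\[
i\partial_tv+\cL v=\one_\Omega(U_0+zU_1)v+O(1),
\]
where the remainder consists of the terms containing $\partial_z^2f$ and $\partial_{X_1}f$. On the other hand, we apply \eqref{eq:F2} to $B$ and $v^\sharp$. On the support of $v$, the other Gaussians are bounded by \eqref{eq:tiny}, so that $\log_+|B|^2$ and $\one_\Omega\log_+|g|^2$ differ by a bounded function. As these functions do not depend on $(\sigma,\theta)$, we obtain
\[
\cR(B+v)=F(B)+\one_\Omega\,v\log_+|g|^2+O(1).
\]
With \eqref{eq:B} and \eqref{eq:affine}, these two identities show that the residual of $B+v$ has norm $O(\tau)$ in $L^1((-2\tau,2\tau);L^2)$.

\smallskip
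\emph{Step 4: truncation.} We fix $\tau$ so that the error of $B+v$ is at most $\err_{\rm push}(w)+\eps/2$. To obtain a path, we replace $B$ by
\[
B^k=\chi(z/k)\sum_j\beta_j^k(X)\,g(t-s_j,z).
\]
Here $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, and the $\beta_j^k$ are mollifications of $\one_{\Omega_j}$ at scale $1/k$. Since $g$ and its derivatives have Gaussian decay, and no $X$-derivative of $B^k$ occurs, the error of $B^k+v$ converges to that of $B+v$ by dominated convergence. We take $\tilde w=B^k+v$ with $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
We apply Lemma \ref{lem:layers} with $\eps/3$, then Lemmas \ref{lem:sorting} and \ref{lem:push} with $\eps\|a\|/3$. The nonzero modes are modified only near the times $t_m\in[\delta,JT_0]$, so \eqref{eq:endpoints} is preserved.
\end{proof}

\section{Superposition argument}\label{sec:superposition}

\subsection{Geometric optics}
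For a profile $f$ and $N\ge1$, set
\[
(\cI_Nf)(t,x)=f^\sharp\Big(\frac{x'}N,z,N^2t,Nx_1\Big)=\sum_nf_n\Big(\frac{x'}N,z\Big)e^{i(nNx_1-n^2N^2t)}.
\]
By the Riemann--Lebesgue lemma, as $N\to\infty$,
\begin{equation}\label{eq:RL}
N^{-(d-1)}\langle\cI_Nf,\cI_N\tilde f\rangle\to\langle f,\tilde f\rangle.
\end{equation}
This holds uniformly in $t$, and also uniformly when $f,\tilde f$ have a fixed finite set of modes and coefficients in a compact subset of $L^2(\R^d)$. Moreover, for $b\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:Hs}
\|\cI_N(be^{in\theta})\|_{H^{\pm s}}=N^{\pm s+\frac{d-1}2}\big(|n|^{\pm s}\|b\|+o(1)\big),
\end{equation}
where $n\ne0$ is required for the minus sign. This follows from Plancherel's theorem, Peetre's inequality and dominated convergence.

\begin{lemma}\label{lem:WKB}
Let $w$ be a path and $\eps>0$. There are a constant $C$ and approximate solutions $\psi^N$, supported in $\{|x'|\le CN,\ |z|\le C\}$, such that $|\psi^N-\cI_Nw|\le CN^{-2}$ and
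\[
\limsup_{N\to\infty}N^{-\frac{d-1}2}\Err(\psi^N)\le\err(w)+\eps.
\]
\end{lemma}

\begin{proof}
On each interval of the subdivision, $F(w^\sharp)$ is a continuous, compactly supported function of $(t,X,z,\sigma,\theta)$. We approximate it uniformly, within $\eps'$, by a finite sum
\[
G=\sum_{n,m}G_{n,m}(t,X,z)e^{i(n\theta-m\sigma)},
\]
whose coefficients are smooth and supported in a compact set independent of $\eps'$. By Bessel's inequality, $G^{\rm res}=\sum_nG_{n,n^2}e^{in\theta}$ satisfies $\|G^{\rm res}-\cR(w)\|\le C\eps'$. Define
\[
\psi^N=\cI_Nw+\frac{\lambda}{N^2}\sum_{m\ne n^2}\frac{G_{n,m}(t,x'/N,z)}{m-n^2}\,e^{i(nNx_1-mN^2t)}.
\]
A direct computation gives
\[
(i\partial_t+\Delta)\psi^N=\cI_N\big(i\partial_tw+\cL w-\lambda G^{\rm res}\big)+\lambda G\big(t,x'/N,z,N^2t,Nx_1\big)+O(N^{-2})
\]
uniformly. Since $F$ is uniformly continuous on bounded sets, $F(\psi^N)-F(\cI_Nw)\to0$ uniformly. Therefore
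\[
\big|(i\partial_t+\Delta)\psi^N-\lambda F(\psi^N)-\cI_N(i\partial_tw+\cL w-\lambda G^{\rm res})\big|\le|\lambda|\eps'+o(1).
\]
All these functions are supported in a set of measure at most $CN^{d-1}$, with $C$ independent of $\eps'$. We apply \eqref{eq:RL} to the main term and to the jumps, and we obtain the bound $\err(w)+C\eps'$.
\end{proof}

\subsection{Adding a cascade to a given solution}
For $J\ge1$, let
\[
\cO_J=\Big\{\varphi\in\Sigma^s\ \Big|\ \inf_{t\in I_J}\|u(t)\|_{H^s}>\frac{(2^s\varrho)^J}{8J^2}\Big\},
\]
where $u$ is the solution with datum $\varphi$. This set is open in $\Sigma^s$ for the $L^2$ distance. Indeed, $(t,\varphi)\mapsto u(t)\in L^2$ is continuous for that distance by Lemma \ref{lem:stability}, the $H^s$-norm is lower semicontinuous on $L^2$, and $I_J$ is compact.

\begin{proposition}\label{prop:add}
Let $J\ge1$ and $\varphi\in\Sigma^s$. There is a sequence $\varphi^N\in\cO_J$ such that
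\[
\varphi^N-\varphi\in C_c^\infty(\{|x|>J\}),\qquad\|\varphi^N-\varphi\|_{\Sigma^s}\le J^{-2},\qquad\|\varphi^N-\varphi\|\to0.
\]
\end{proposition}

\begin{proof}
Let $\eps=\frac15\varrho^Je^{-2|\lambda|T}$, and let $a,\tilde a,w$ be given by Proposition \ref{prop:profile}. Lemma \ref{lem:WKB} provides $\psi^N$ such that
\[
\limsup_{N\to\infty}N^{-\frac{d-1}2}\Err(\psi^N)\le2\eps\|a\|.
\]
With a constant $\eta>0$ to be chosen, we set
\[
\kappa=\frac{N^{-s-\frac{d-1}2}}{4J^2\|a\|},\qquad D=\eta N^s,\qquad x_N=(D,0,\dots,0),
\]
and
\[
\varphi^N=\varphi+\kappa\,(\cI_Nw(0))(0,\cdot-x_N).
\]

\emph{Size of the perturbation.} Its $L^2$-norm is $O(N^{-s})$. By \eqref{eq:endpoints} and \eqref{eq:Hs}, its $H^s$-norm is at most $\frac1{2J^2}+o(1)$: the zero mode, however large, does not contribute in the limit. Since $s>1$, for large $N$ both the perturbation and $\psi^N(t,\cdot-x_N)$ are supported in the ball $\{|x-x_N|<D/2\}$. In particular $\||x|(\varphi^N-\varphi)\|\le CDN^{-s}=C\eta$, where $C$ does not depend on $\eta$. We fix $\eta$ with $C\eta\le\frac1{4J^2}$. The three stated properties of $\varphi^N-\varphi$ then hold for large $N$.

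\emph{Decoupling.} Let $u$ and $u^N$ be the solutions with data $\varphi$ and $\varphi^N$. Let $\chi\in C_c^\infty(\{|x|<\frac12\};[0,1])$ be equal to $1$ for $|x|\le\frac14$, and set $\chi_D=\chi(\cdot/D)$. The residual of $\chi_Du$ is
\[
2\nabla\chi_D\cdot\nabla u+(\Delta\chi_D)u-\lambda(\chi_D\log\chi_D^2)u.
\]
For $D\ge1$, its $L^2$-norm is at most
\[
\frac CD\,\big\||\nabla u|+(1+|x|)|u|\big\|_{L^2(|x|\ge D/4)}.
\]
Since $u\in L^\infty([0,T];\Sigma^1)$, dominated convergence gives $\Err(\chi_Du)=o(1/D)=o(N^{-s})$. Similarly, $\|(1-\chi_D)\varphi\|=o(N^{-s})$.

The two terms of
\[
v=\chi_Du+\kappa e^{-i\lambda t\log\kappa^2}\psi^N(t,\cdot-x_N)
\]
have disjoint supports. By \eqref{eq:scaling}, $\Err(v)\le\Err(\chi_Du)+\kappa\Err(\psi^N)$, and we also have $\|\varphi^N-v(0)\|=o(N^{-s})$. Since $\kappa N^{(d-1)/2}$ is a fixed multiple of $N^{-s}$, Lemma \ref{lem:stability} yields
\begin{equation}\label{eq:close}
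\sup_{[0,T]}\|u^N-v\|\le\kappa N^{\frac{d-1}2}\|a\|\Big(\frac25\varrho^J+o(1)\Big).
\end{equation}

\emph{Lower bound.} Let $\zeta^N=\cI_N(\tilde ae^{i2^J\theta})(t,\cdot-x_N)$. For large $N$ its support does not meet that of $\chi_D$. By \eqref{eq:endpoints}, \eqref{eq:RL} and \eqref{eq:close}, we have, uniformly for $t\in I_J$,
\[
|\langle u^N(t),\zeta^N\rangle|\ge\kappa N^{d-1}\|a\|^2\Big(\frac35\varrho^J-o(1)\Big).
\]
By \eqref{eq:Hs}, $\|\zeta^N\|_{H^{-s}}=N^{-s+\frac{d-1}2}\big(2^{-Js}\|a\|+o(1)\big)$. Hence
\[
\inf_{t\in I_J}\|u^N(t)\|_{H^s}\ge\Big(\frac35-o(1)\Big)\frac{(2^s\varrho)^J}{4J^2},
\]
and $\varphi^N\in\cO_J$ for large $N$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{eq:rho}, the number
\[
\gamma=\frac{\log(2^s\varrho)}{2|\lambda|T_0}
\]
is positive, and it depends only on $s$. If $\varphi\in\cO_J$, then
\begin{equation}\label{eq:growth}
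e^{-\gamma|\lambda|t}\|u(t)\|_{H^s}\ge\frac{(2^s\varrho)^{J/2-1}}{8J^2}\qquad\text{for all }t\in I_J,
\end{equation}
and the right-hand side tends to infinity with $J$.

By Proposition \ref{prop:add}, for every $J_0$ the open set $\bigcup_{J\ge J_0}\cO_J$ is dense in the Banach space $\Sigma^s$. By Baire's theorem, the intersection of these sets over $J_0$ is a dense $G_\delta$. With \eqref{eq:growth}, this proves (ii).

To prove (i), let $J_0\ge1$ and start from any $\varphi_{J_0}\in C_c^\infty(\R^d)$. Put $\mathcal B_{J_0}=\Sigma^s$. Using Proposition \ref{prop:add} and the openness of $\cO_J$, we construct inductively, for $J>J_0$, data $\varphi_J$ and radii $r_J>0$ such that
\begin{gather*}
\varphi_J-\varphi_{J-1}\in C_c^\infty(\{|x|>J\}),\qquad\|\varphi_J-\varphi_{J-1}\|_{\Sigma^s}\le J^{-2},\\
\mathcal B_J:=\{f\in\Sigma^s\mid\|f-\varphi_J\|\le r_J\}\subset\cO_J\cap\mathcal B_{J-1}.
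\end{gather*}
The sequence $(\varphi_J)$ converges in $\Sigma^s$ to some $\varphi$ with $\|\varphi-\varphi_{J_0}\|_{\Sigma^s}\le1/J_0$. This limit is smooth, because the sum of the perturbations is locally finite. It belongs to every $\mathcal B_J$, hence to $\cO_J$ for all $J>J_0$. The intervals $I_J$ cover a half-line, so \eqref{eq:growth} gives $\|u(t)\|_{H^s}\ge e^{\gamma|\lambda|t}$ for all large $t$. Since $C_c^\infty(\R^d)$ is dense in $\Sigma^s$ and $J_0$ is arbitrary, such data are dense.
\end{proof}

\section{Conclusion and perspectives}\label{sec:conclusion}

In dimension $d\ge2$, the exponent $s=1$ separates two regimes for \eqref{logNLS}. For $s\le1$ the growth of the $H^s$-norm is at most logarithmic. For $1<s\le2$ the norm remains finite, but it can grow exponentially, whatever the sign of $\lambda$. The following questions are not settled by our method.

\begin{itemize}
\item Does exponential growth occur on the line? The resonance of Section \ref{sec:toy} is one-dimensional, but we need a second variable to store the backgrounds and to dispose of the remainders.
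\item Does it occur on the torus? Our cascades are separated from each other in space, which is impossible on a compact domain.
\item Can the datum be taken in the Schwartz class? The data of Theorem \ref{th:main}(i) are smooth and belong to $\Sigma^s$, but the starting frequencies of the successive cascades increase very fast. We obtain no bound on these data in Sobolev spaces of order larger than $s$.
\item What is the best rate? For $s=2$, the proof of Proposition \ref{prop:upper} bounds $\|\partial_tu(t)\|$ by a multiple of $e^{2|\lambda|t}$, whereas our constant $\gamma$ is small and has not been optimized.
\end{itemize}

\end{document}
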